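\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vtB}{\vartheta_B}
\newcommand{\tvt}{\tilde\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\vc}[1]{\boldsymbol{#1}}
\newcommand{\vu}{\vc{u}}
\newcommand{\bphi}{\vc{\varphi}}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\Ds}{\mathbb{D}_x}
\newcommand{\Dz}{\mathbb{D}^0_x}
\newcommand{\Td}{\mathbb{T}^3}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\cA}{\mathcal{A}}
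\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\tr}{tr}

\title{Global weak solutions to the Navier--Stokes--Fourier system with density and temperature dependent transport coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Dirichlet problem for the Navier--Stokes--Fourier system in a bounded three-dimensional Lipschitz domain has a global weak solution for all finite energy data when the shear viscosity, the bulk viscosity and the heat conductivity depend on both the density and the temperature. No algebraic relation between the coefficients is required. At a fixed temperature, the viscosities may vary with the density by an arbitrarily large finite factor. The solutions are obtained by penalization. The effective viscous flux identity, which is not available in this setting, is replaced by a local elliptic problem on the probability space of a Young measure.
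\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the \emph{Navier--Stokes--Fourier system}
\begin{align}
\partial_t\vr+\Div(\vr\vu)&=0,\label{i1}\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\Grad p&=\Div\bS+\vr\vc g,\label{i2}\\
\partial_t(\vr s)+\Div(\vr s\vu)+\Div\Big(\frac{\vc q}{\vt}\Big)&=\frac1\vt\Big(\bS:\Ds\vu-\frac{\vc q\cdot\Grad\vt}{\vt}\Big)\label{i3}
\end{align}
for the density $\vr$, the temperature $\vt$ and the velocity $\vu$ of a fluid with pressure $p(\vr,\vt)$ and entropy $s(\vr,\vt)$. We take the laws of Newton and Fourier in their general form,
\begin{equation}\label{i4}
\bS=2\mu(\vr,\vt)\,\Dz\vu+\eta(\vr,\vt)\,\Div\vu\,\bI,\qquad \vc q=-\kappa(\vr,\vt)\Grad\vt .
\end{equation}
Here $\Ds\vu$ is the symmetric part of $\Grad\vu$ and $\Dz\vu$ is the traceless part of $\Ds\vu$. The fluid occupies a bounded domain $\Omega\subset R^3$, with
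\begin{equation}\label{i5}
\vu|_{\partial\Omega}=0,\qquad \vt|_{\partial\Omega}=\vtB .
\end{equation}

The large data theory of compressible fluids rests on the effective viscous flux identity of Lions \cite{Li}. For constant viscosities and barotropic flows, see also \cite{FNP} and the recent extensions \cite{HPZ,LZ} to smaller adiabatic exponents. Feireisl \cite{Fe} showed that the identity persists for $\mu=\mu(\vt)$. The reason is that the temperature has a spatial gradient, so $\mu(\vt)$ commutes with the Riesz transforms up to a compact error. This is the basis of the existence theory of Feireisl and Novotn\'y \cite{FN}, of its extension to the boundary conditions \eqref{i5} by Chaudhuri and Feireisl \cite{CF}, and of the penalization method on Lipschitz domains of Basari\'c, Feireisl, Luk\'a\v cov\'a-Medvid'ov\'a, Mizerov\'a and Yuan \cite{BFLMY}. In \cite{BFLMY,CF,FN} the transport coefficients are independent of the density. The density has no regularity that would support the commutator argument.

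The transport coefficients of real fluids do depend on the density. The large data results that allow this use a special structure. Bresch and Desjardins \cite{BD} treat heat conducting fluids whose viscosities are functions of $\vr$ alone and are tied by a differential relation; see also \cite{GX} and, in the barotropic case, \cite{BVY,VY}. Vaigant and Kazhikhov \cite{VK} consider planar barotropic flows with constant shear viscosity. The flux identity also loses its sign for anisotropic stresses. That case was studied by Bresch and Jabin \cite{BJ} for small anisotropy and by Bresch and Burtea \cite{BB} in the absence of inertia.

We establish the following.
\begin{itemize}
\item Problem \eqref{i1}--\eqref{i5} has a global weak solution, in the sense of \cite{BFLMY,CF}, for all finite energy data. All three coefficients may depend on both state variables, with no relation between them and no smallness of their variation.
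\item The domain and the boundary temperature need only be Lipschitz. The regular harmonic extension of $\vtB$ postulated in \cite{BFLMY} is not needed.
\end{itemize}
We know of no earlier large data existence theorem for \eqref{i1}--\eqref{i4} in three dimensions with a general shear viscosity $\mu(\vr,\vt)$.

The main step is the strong convergence of the approximate densities. Lions tests the momentum equation with $\Grad\Delta_x^{-1}b(\vr)$. We use instead a whole algebra of fields, generated from bounded functions of the density by repeated multiplication and singular integration. All its elements have a controlled material derivative. At almost every point, the joint Young measure of this algebra carries a Helmholtz decomposition, and the slowly varying part of the velocity gradient solves an elliptic problem with the random viscosity $\mu(R,\vt(t,x))$, where $R$ represents the oscillating density. The energy estimate for this problem bounds the growth rate of density oscillations along particle paths.

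Two further difficulties come from heat conduction. First, the growth rate contains the full dissipation $\bS:\Ds\vu$, whereas the entropy balance controls only $\bS:\Ds\vu/\vt$. We recover the missing factor from a quantitative form of the Third law. Second, if $\kappa$ depends on $\vr$, the entropy flux is not a gradient, and the integration by parts used in \cite{BFLMY,CF} to bound the ballistic energy is impossible. We use a boundary layer extension of $\vtB$ instead.

Several ideas are borrowed. The ballistic energy comes from \cite{CF}, the penalization of the domain from \cite{BFLMY}, and the compactness argument for the temperature from \cite{FN}. The boundary layer extension is Hopf's \cite{Ho}. A constraint on $\Div\vu$ was used to bound the density by Feireisl, Liao and M\'alek \cite{FLM}. Our local problem is modelled on the corrector equation of stochastic homogenization \cite{JKO}. Measuring oscillations by a homogeneous defect of $\vr^\gamma$ is close to \cite{BB}. A bound on the variance of the Young measure replaces square integrability of the density also in \cite{LZ}. For related Gronwall arguments along rough flows, see \cite{CDL,Ma}.

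Section \ref{M} contains the hypotheses and the main result. In Section \ref{U} we introduce the penalized problem and derive uniform bounds. The Galerkin approximation is removed in Section \ref{G}, and the penalization in Section \ref{C}.

\section{Constitutive equations, weak solutions, main result}\label{M}

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the approximation parameters. Lebesgue measure is omitted from integrals.

\subsection{Physical domain and data}

Let $\Omega\subset R^3$ be a bounded Lipschitz domain, $T>0$, and $\vc g\in L^\infty((0,T)\times\Omega;R^3)$. Let $\vtB$ be a strictly positive Lipschitz function on $[0,T]\times\partial\Omega$. The initial data are measurable and satisfy
\begin{equation}\label{M1}
\vr_0\ge0,\quad \vt_0>0,\quad \vc m_0=0\ \text{on }\{\vr_0=0\},\quad
\int_\Omega\Big(\frac{|\vc m_0|^2}{\vr_0}+\vr_0^{5/3}+\vt_0^4\Big)<\infty .
\end{equation}

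\subsection{Constitutive equations}

As in \cite{BFLMY,CF,FN}, the fluid is a monatomic gas with radiation. With $Z=\vr/\vt^{3/2}$ and $a>0$,
\begin{equation}\label{M2}
p=\vt^{5/2}P(Z)+\frac a3\vt^4,\qquad \vr e=\frac32\vt^{5/2}P(Z)+a\vt^4,\qquad \vr s=\vr\,\mathcal S(Z)+\frac{4a}3\vt^3 .
\end{equation}
Here $P\in C^1[0,\infty)\cap C^\infty(0,\infty)$, $P(0)=0$, $P'>0$, and, for $Z>0$,
\begin{equation}\label{M3}
\begin{gathered}
0<Q(Z):=\tfrac53P(Z)-ZP'(Z)\le cZ^{1/3},\\
\lim_{Z\to\infty}\frac{P(Z)}{Z^{5/3}}=p_\infty>0,\qquad \mathcal S(Z)=\frac32\int_Z^\infty\frac{Q(z)}{z^2}\,{\rm d}z .
\end{gathered}
\end{equation}
Gibbs' relation $\vt Ds=De+pD(1/\vr)$ then holds. The upper bound on $Q$ says that the molecular specific heat is $O(\vt/\vr^{2/3})$. This is Sommerfeld's law, which is satisfied by the ideal Fermi gas.

Since $P(Z)-p_\infty Z^{5/3}=Z^{5/3}\int_Z^\infty Q(z)z^{-8/3}\,{\rm d}z$, we have
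\begin{equation}\label{M4}
p=p_\infty\vr^{5/3}+p_1(\vr,\vt)+\frac a3\vt^4,\qquad p_1\ge0,\qquad p_1+\vr|\partial_\vr p_1|\lesssim\vr^{1/3}\vt^2 .
\end{equation}
The functions $p$, $\vr e$, $\vr s$ are continuous on $[0,\infty)^2$, and direct computation gives
\begin{gather}
\vr^{5/3}+\vt^4\lesssim\vr e\lesssim1+\vr^{5/3}+\vt^4,\qquad 0\le\vr s\lesssim\vr^{1/3}\vt+\vt^3\lesssim\vr^{1/2}+\vt^3,\label{M5}\\
\vr\,\partial_\vt e\ge4a\vt^3,\qquad 0<\partial_\vt p\le\tfrac23\vr\,\partial_\vt e.\label{M6}
\end{gather}

\subsection{Transport terms}

The coefficients $\mu,\eta,\kappa$ are continuous on $[0,\infty)^2$ and smooth on $(0,\infty)^2$. We assume that there are functions $\mu_0,\eta_0\in C[0,\infty)\cap C^\infty(0,\infty)$ of the temperature, and positive constants $\underline\mu,\underline\kappa,c$, such that
\begin{gather}
\underline\mu\le\mu_0(\vt)\le c(1+\vt),\qquad 0\le\eta_0(\vt)\le c\mu_0(\vt),\label{M7}\\
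\mu_0\le\mu,\quad \mu+\vr|\partial_\vr\mu|\le c\mu_0,\qquad
\eta_0\le\eta,\quad \eta+\vr|\partial_\vr\eta|\le c(1+\eta_0),\label{M8}\\
\underline\kappa(1+\vt^\beta)\le\kappa\le c(1+\vt^\beta+\vr).\label{M9}
\end{gather}
The constant $c$ may be arbitrarily large. The exponent $\beta$ satisfies one of the conditions
\begin{equation}\label{M10}
\text{(A)}\quad \beta>6\ \text{ and }\ \mu_0(\vt)\ge\underline\mu(1+\vt),\qquad\qquad \text{(B)}\quad\beta>8 .
\end{equation}

\subsection{Weak solutions}

We use the concept of solution of \cite{BFLMY,CF}. Set
\[
\varsigma=\frac1\vt\,\bS:\Ds\vu+\kappa\,|\Grad\log\vt|^2,\qquad
E_0=\frac{|\vc m_0|^2}{2\vr_0}+(\vr e)(\vr_0,\vt_0),\qquad S_0=(\vr s)(\vr_0,\vt_0).
\]

\begin{Definition}[{\bf Weak solution of the Dirichlet problem}]\label{MD}
A \emph{weak solution} of \eqref{i1}--\eqref{i5} is a triple $(\vr,\vt,\vu)$ with $\vr\ge0$, $\vt>0$ a.e.,
\[
\vr|\vu|^2+\vr^{5/3}+\vt^4\in L^\infty(0,T;L^1(\Omega)),\qquad \vu,\ \vt,\ \vt^{\beta/2},\ \log\vt\in L^2(0,T;W^{1,2}(\Omega)),
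\]
which satisfies \eqref{i5} in the sense of traces and has the following properties.
\begin{itemize}
\item[(i)] \emph{Equation of continuity.} For $b(\vr)=\vr$ and for every $b\in C^1[0,\infty)$ with $b'\in C_c[0,\infty)$,
\[
\int_0^T\!\!\int_\Omega\Big[b(\vr)(\partial_t\varphi+\vu\cdot\Grad\varphi)+\big(b(\vr)-\vr b'(\vr)\big)\Div\vu\,\varphi\Big]=-\int_\Omega b(\vr_0)\varphi(0)
\]
for all $\varphi\in C^1_c([0,T)\times\overline\Omega)$.
\item[(ii)] \emph{Momentum equation.} For all $\bphi\in C^1_c([0,T)\times\Omega;R^3)$,
\[
\int_0^T\!\!\int_\Omega\Big[\vr\vu\cdot\partial_t\bphi+(\vr\vu\otimes\vu+p\bI-\bS):\Grad\bphi+\vr\vc g\cdot\bphi\Big]=-\int_\Omega\vc m_0\cdot\bphi(0).
\]
\item[(iii)] \emph{Entropy inequality.} For all $0\le\varphi\in C^1_c([0,T)\times\Omega)$,
\[
\int_0^T\!\!\int_\Omega\Big[\vr s(\partial_t\varphi+\vu\cdot\Grad\varphi)+\frac{\vc q}\vt\cdot\Grad\varphi+\varsigma\varphi\Big]\le-\int_\Omega S_0\varphi(0).
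\]
\item[(iv)] \emph{Ballistic energy inequality.} For every strictly positive Lipschitz function $\tvt$ on $[0,T]\times\overline\Omega$ with $\tvt|_{\partial\Omega}=\vtB$, and a.e. $\tau\in(0,T)$,
\begin{multline*}
\int_\Omega\Big(\frac12\vr|\vu|^2+\vr e-\tvt\vr s\Big)(\tau)+\int_0^\tau\!\!\int_\Omega\tvt\varsigma\\
\le\int_\Omega\big(E_0-\tvt(0)S_0\big)+\int_0^\tau\!\!\int_\Omega\Big[\vr\vc g\cdot\vu-\vr s(\partial_t\tvt+\vu\cdot\Grad\tvt)-\frac{\vc q}\vt\cdot\Grad\tvt\Big].
\end{multline*}
\end{itemize}
\end{Definition}

\subsection{Main result}

\begin{Theorem}[{\bf Global existence}]\label{MT}
Let $\Omega\subset R^3$ be a bounded Lipschitz domain, $T>0$, $\vc g$ bounded, and $\vtB$ Lipschitz and strictly positive. Assume \eqref{M2}, \eqref{M3} and \eqref{M7}--\eqref{M10}. Then, for all initial data satisfying \eqref{M1}, problem \eqref{i1}--\eqref{i5} has a weak solution in the sense of Definition \ref{MD}. In addition, $\bS:\Ds\vu\in L^1((0,T)\times\Omega)$.
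\end{Theorem}

\begin{Remark}
Case (A) has the temperature growth assumed in \cite{BFLMY}. It includes $\mu=\hat\mu(\vr)(1+\vt)$ for any smooth $\hat\mu$ lying between two positive constants with $\vr\hat\mu'$ bounded. Case (B) also allows viscosities that are bounded or grow like $\sqrt\vt$. Arbitrary smooth positive coefficients prescribed on a compact subset of $(0,\infty)^2$ can be extended so that \eqref{M7}--\eqref{M10} hold.
\end{Remark}

\begin{Remark}
Two hypotheses are stronger than in \cite{BFLMY}. We take smooth constitutive functions, which is used only to construct approximate solutions. We also impose the Third law with the rate in \eqref{M3}, which gives the bound on $\bS:\Ds\vu$.
\end{Remark}

The next three sections contain the proof.

\section{Penalized problem and uniform bounds}\label{U}

\subsection{Penalized problem}

Place $\overline\Omega$ inside an open cube, and identify the cube with a flat torus $\Td$. Fix $\xi\in C^\infty(\Td)$ with $\xi=0$ on $\overline\Omega$ and $\xi>0$ elsewhere. Extend $\vtB$ to a strictly positive Lipschitz function on $[0,T]\times\Td$. Outside $\Omega$, set $\vc g=0$ and $(\vr_0,\vc m_0,\vt_0)=(0,0,\vtB(0))$. Choose smooth positive functions $\vr_{0,\ep},\vt_{0,\ep}$ and trigonometric polynomials $\vu_{0,\ep}$ such that, as $\ep\to0$,
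\[
\vr_{0,\ep}\to\vr_0\ \text{in }L^{5/3}(\Td),\qquad \vt_{0,\ep}\to\vt_0\ \text{in }L^4(\Td),\qquad
\sqrt{\vr_{0,\ep}}\,\vu_{0,\ep}\to\vc m_0/\sqrt{\vr_0}\ \text{in }L^2(\Td).
\]

For a scalar or a matrix $z$, let $[z]_\ep$ be its nearest point in the closed ball of radius $1/\ep$, and let $h_\ep(z)=z-[z]_\ep$. Define
\begin{gather*}
\bS_\ep(\vr,\vt,\Grad\vu)=2\mu_0\Dz\vu+2(\mu-\mu_0)[\Dz\vu]_\ep+\eta[\Div\vu]_\ep\bI,\qquad \bF_\ep=\bS_\ep-p\bI,\\
\sigma=\bS_\ep:\Grad\vu,\qquad \sigma^\flat=\min\{\sigma,1/\ep\}.
\end{gather*}
Then
\begin{equation}\label{U1}
|\bS_\ep|\lesssim(1+\vt)|\Grad\vu|,\qquad \sigma\ge2\mu_0|\Dz\vu|^2+\eta_0[\Div\vu]_\ep^2 .
\end{equation}

Let $X_N$ be the space of vector valued trigonometric polynomials of degree at most $N$, with $N$ so large that $\vu_{0,\ep}\in X_N$. Let $\Lambda\ge1$. We look for $\vr,\vt$ and a Lipschitz map $\vu:[0,T]\to X_N$, with the above initial data, such that
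\begin{gather}
\partial_t\vr+\Div(\vr\vu)=0,\label{U2}\\
\partial_t(\vr e)+\Div(\vr e\vu)-\Div(\kappa\Grad\vt)=\sigma^\flat-p\,\Div\vu-\frac\xi\ep(1+\vt^\beta)(\vt-\vtB),\label{U3}\\
\int_{\Td}\Big[\Big(\vr(\partial_t\vu+\vu\cdot\Grad\vu-\vc g)+\frac\xi\ep\vu\Big)\cdot\bphi+\bF_\ep:\Grad\bphi+\Lambda h_\ep(\Div\vu)\Div\bphi\Big]=0\label{U4}
\end{gather}
for all $\bphi\in X_N$. The terms with $\xi$ enforce the boundary conditions. The term with $\Lambda$ enforces $|\Div\vu|\le1/\ep$.

Local solvability follows from the usual fixed point argument. Replace $\vu$ in \eqref{U2}, \eqref{U3} by a given Lipschitz map $\vc v:[0,\tau]\to X_N$. Equation \eqref{U2} is solved by characteristics. By Gibbs' relation, \eqref{U3} becomes
\[
\vr\,\partial_\vt e\,(\partial_t\vt+\vc v\cdot\Grad\vt)-\Div(\kappa\Grad\vt)=\sigma^\flat-\vt\,\partial_\vt p\,\Div\vc v-\frac\xi\ep(1+\vt^\beta)(\vt-\vtB).
\]
By \eqref{M6}, $\partial_t\vt\le(4a\ep)^{-1}+\vt|\Div\vc v|$ at a spatial maximum exceeding $1+\sup\vtB$. Likewise, $\partial_t\vt\ge-\vt|\Div\vc v|$ at a spatial minimum below $\inf\vtB$. Hence
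\begin{equation}\label{U5}
C^{-1}\le\vr,\vt\le C,\qquad C=C\Big(\ep,\int_0^\tau\|\Div\vc v\|_{L^\infty}\Big).
\end{equation}
In this range, \eqref{U3} is a uniformly parabolic quasilinear equation in divergence form for $\vr e$, with H\"older data. It has a unique classical solution, which obeys Schauder estimates and therefore depends continuously on $\vc v$; see \cite[Chapter V]{LSU}. Now determine $\vu$ from \eqref{U4}, with $\vc v$ in place of $\vu$ in all terms except $\partial_t\vu$. The Lipschitz constant of $\vu$ is controlled by $\sup|\vc v|$. Schauder's fixed point theorem gives a solution for small $\tau$, which can be continued as long as $\vu$ stays bounded in $X_N$.

\subsection{Ballistic and mechanical energy}

Dividing \eqref{U3} by $\vt$ gives
\begin{equation}\label{U6}
\partial_t(\vr s)+\Div(\vr s\vu-\kappa\Grad\log\vt)=\varsigma^\flat-\frac\xi\ep\,\frac{(1+\vt^\beta)(\vt-\vtB)}\vt,
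\qquad \varsigma^\flat=\frac{\sigma^\flat}\vt+\kappa|\Grad\log\vt|^2 .
\end{equation}
Put
\[
J=\Lambda h_\ep(\Div\vu)\Div\vu+\frac\xi\ep|\vu|^2\ge0,\qquad \Pi=\frac{(1+\vt^\beta)(\vt-\vtB)^2}\vt\ge0 .
\]
Taking $\bphi=\vu$ in \eqref{U4} and using \eqref{U2}, we obtain the mechanical energy balance
\begin{equation}\label{U7}
\frac{\rm d}{{\rm d}t}\int_{\Td}\Big(\frac12\vr|\vu|^2+\frac32p_\infty\vr^{5/3}\Big)+\int_{\Td}(\sigma+J)
=\int_{\Td}\Big[\Big(p_1+\frac a3\vt^4\Big)\Div\vu+\vr\vc g\cdot\vu\Big].
\end{equation}
Let $\tvt$ be strictly positive and Lipschitz, with $\tvt=\vtB$ outside $\Omega$. Add the kinetic energy balance to the integral of \eqref{U3}, and subtract \eqref{U6} tested with $\tvt$. The result is
\begin{multline}\label{U8}
\frac{\rm d}{{\rm d}t}\int_{\Td}\Big(\frac12\vr|\vu|^2+\vr e-\tvt\vr s\Big)+\int_{\Td}\Big(\tvt\varsigma^\flat+\sigma-\sigma^\flat+J+\frac\xi\ep\Pi\Big)\\
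=\int_{\Td}\Big[\vr\vc g\cdot\vu-\vr s(\partial_t\tvt+\vu\cdot\Grad\tvt)+\kappa\Grad\log\vt\cdot\Grad\tvt\Big].
\end{multline}

\subsection{Energy estimates}

We use the Poincar\'e and Korn inequalities on the torus,
\begin{equation}\label{U9}
\|v\|_{W^{1,2}}^2\lesssim\int_{\Td}\big(|\Grad v|^2+\xi v^2\big),\qquad \|\Grad\vc v\|^2_{L^2}\le2\|\Dz\vc v\|_{L^2}^2 .
\end{equation}

\begin{Lemma}\label{LU}
For each $\lambda>0$ there is a Lipschitz function $\Theta$, with $\inf\vtB\le\Theta\le\sup\vtB$ and $\Theta=\vtB$ outside $\Omega$, such that
\[
\int_{\Td}|\Grad\Theta(t)|^2v^2\le\lambda\int_{\Td}|\Grad v|^2+C(\lambda)\int_{\Td}\xi v^2\qquad\text{for all }t\in[0,T],\ v\in W^{1,2}(\Td).
\]
\end{Lemma}

\begin{proof}
Let $d(x)={\rm dist}(x,\Td\setminus\Omega)$, $\zeta=\min\{1,[\delta\log(\delta/d)]^+\}$, and $\Theta=\zeta\vtB+(1-\zeta)\inf\vtB$. Then $|\Grad\Theta|\le w:=C(1_{\{d<\delta\}}+|\Grad\zeta|)$. The function $w$ is bounded, and $w\le2C\delta/d$ in $\Omega$. Hardy's inequality in the Lipschitz domain $\Omega$ allows us to fix $\delta$ so that $\int w^2v^2\le\frac\lambda2\int|\Grad v|^2$ for $v\in W^{1,2}_0(\Omega)$.

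If the assertion failed with $w$ in place of $|\Grad\Theta|$, there would be functions $v_n$ with
\[
1=\int w^2v_n^2\ge\lambda\int|\Grad v_n|^2+n\int\xi v_n^2 .
\]
A subsequence converges weakly in $W^{1,2}$ and strongly in $L^2$. Its limit $v$ vanishes outside $\Omega$, so $v\in W^{1,2}_0(\Omega)$. Thus $1=\int w^2v^2\le\frac12$, which is absurd.
\end{proof}

\begin{Proposition}\label{PU}
For all sufficiently small $\ep$, the solution of \eqref{U2}--\eqref{U4} exists on $[0,T]$. Uniformly in $\ep$, $N$ and $\Lambda$,
\begin{gather}
\sup_t\int_{\Td}\big(\vr|\vu|^2+\vr^{5/3}+\vt^4\big)+\int_0^T\big\|(\vu,\vt,\vt^{\beta/2},\log\vt)\big\|^2_{W^{1,2}}\lesssim1,\label{U10}\\
\int_0^T\!\!\int_{\Td}\Big(\vt^{\beta+8/3}+\sigma+\varsigma^\flat+J+\frac\xi\ep\Pi\Big)\lesssim1.\label{U11}
\end{gather}
\end{Proposition}

\begin{proof}
The total mass is conserved. Take $\tvt=\Theta$ in \eqref{U8}. We have
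\[
\kappa\Grad\log\vt\cdot\Grad\Theta\le\frac\Theta2\kappa|\Grad\log\vt|^2+\frac{c}{2\inf\vtB}(1+\vr+\vt^\beta)|\Grad\Theta|^2 .
\]
Moreover,
\[
|\Grad\vt^{\beta/2}|^2+|\Grad\vt|^2+|\Grad\log\vt|^2\lesssim\kappa|\Grad\log\vt|^2,\qquad \vt^\beta+|\log\vt|^2\lesssim1+\Pi .
\]
Apply Lemma \ref{LU} to $v=\vt^{\beta/2}$. Choosing first $\lambda$ and then $\ep$ small, we absorb $\int\vt^\beta|\Grad\Theta|^2$ in the left-hand side of \eqref{U8}, up to a constant. The function $\Theta$ is now fixed. By \eqref{U9}, the remaining dissipation controls $\|(\vt,\vt^{\beta/2},\log\vt)\|_{W^{1,2}}^2$, again up to a constant. By \eqref{M5} and $\beta>6$, for every $\delta>0$,
\begin{equation}\label{U12}
\vr s\,|\partial_t\Theta+\vu\cdot\Grad\Theta|\le\delta(|\vu|^2+\vt^\beta)+C(\delta)(1+\vr).
\end{equation}

In case (A),
\[
\Theta\sigma^\flat/\vt+\sigma-\sigma^\flat\gtrsim\sigma/(1+\vt)\gtrsim|\Dz\vu|^2 .
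\]
Thus the dissipation controls $\|\vu\|^2_{W^{1,2}}$ as well. In case (B) we obtain this control by adding \eqref{U7} to \eqref{U8}. By \eqref{M4},
\begin{equation}\label{U13}
\Big(p_1+\frac a3\vt^4\Big)^2\lesssim\vt^8+\vr^{4/3},
\end{equation}
so the additional pressure term is at most $\delta(|\Grad\vu|^2+\vt^\beta)+C(\delta)(1+\vr^{5/3})$.

In both cases the $\delta$-terms are absorbed. By \eqref{M5}, the ballistic energy dominates $\vr|\vu|^2+\vr^{5/3}+\vt^4$ up to constants. Gronwall's lemma gives \eqref{U10} and the last three bounds in \eqref{U11}. Next,
\[
\int\vt^{\beta+8/3}\le\|\vt^{\beta/2}\|^2_{L^6}\|\vt\|_{L^4}^{8/3} .
\]
Since $\beta+8/3>8$, \eqref{U13} shows that the right-hand side of \eqref{U7} is bounded in $L^1(0,T)$. This bounds $\sigma$.

Finally, \eqref{U10} and \eqref{U5} bound $\vr$ from below for fixed $\ep,N$. Hence $\vu$ stays bounded in $X_N$, and the solution is global.
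\end{proof}

Since $h_\ep(z)z=h_\ep(z)^2+|h_\ep(z)|/\ep$, the bound on $J$ yields
\begin{equation}\label{U14}
\int_0^T\!\!\int_{\Td}h_\ep(\Div\vu)^2\lesssim\frac1\Lambda,\qquad \Lambda\int_0^T\!\!\int_{\Td}|h_\ep(\Div\vu)|\lesssim\ep .
\end{equation}
We also have $\|f\|_{L^\infty}\lesssim\|f\|_{L^2}^{2/5}\|f\|_{W^{1,\infty}}^{3/5}$ and $\|h_\ep(\Div\vu)\|_{W^{1,\infty}}\le C(N)\|\vu\|_{W^{1,2}}$. We may therefore fix $\Lambda=\Lambda(N)$ so large that
\begin{equation}\label{U15}
\int_0^T\|h_\ep(\Div\vu)\|_{L^\infty}\le\frac1N .
\end{equation}
The constant in \eqref{U5} is then independent of $N$.

\section{Convergence of the Galerkin approximations}\label{G}

From now on we pass to subsequences without relabelling, and abbreviate $L^r(0,T;X)$ by $L^rX$.

\subsection{Compactness tools}

For $\vu\in L^2W^{1,2}(\Td)$, define the material derivative in distributions by
\[
D_{\vu}f=\partial_tf+\Div(f\vu)-f\,\Div\vu .
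\]
We use the following consequence of the commutator lemma of DiPerna and Lions \cite{DL}. Let $f=(f^1,\dots,f^m)$ belong to $L^\infty L^r$ for all $r<\infty$, and let $D_{\vu}f\in L^1L^q$ for some $q>1$. If $F\in C^1(R^m)$ has a gradient of polynomial growth, then
\begin{equation}\label{DL}
D_{\vu}F(f)=\nabla F(f)\cdot D_{\vu}f .
\end{equation}
Initial values are included by setting $\vu=0$ and $f=f(0)$ for $t<0$.

In the next two lemmas, $O$ is either $\Omega$ or $\Td$.

\begin{Lemma}\label{LG1}
Let $1<r,q<\infty$ be such that $W^{1,q}(O)$ is compactly embedded in $L^{r'}(O)$. Let $f_n\to f$ weakly-(*) in $L^\infty L^r(O)$ and $v_n\to v$ weakly in $L^2W^{1,q}(O)$. Suppose that $t\mapsto\int_Of_n\varphi$ is bounded in $BV(0,T)$ for each $\varphi$ in a dense subset of $L^{r'}(O)$. Then $\int_0^T\!\int_O\chi f_nv_n\to\int_0^T\!\int_O\chi fv$ for all $\chi\in C^1([0,T]\times\overline O)$.
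\end{Lemma}

\begin{proof}
By Helly's theorem, every subsequence has a further subsequence with $f_n(t)\to f(t)$ weakly in $L^r(O)$ for a.e. $t$. This convergence is strong in $W^{1,q}(O)^*$. By dominated convergence, $f_n\to f$ in $L^2(0,T;W^{1,q}(O)^*)$.
\end{proof}

The next lemma is the argument of \cite[Chapter 3]{FN}. It does not involve the transport coefficients.

\begin{Lemma}\label{LG2}
Let $\vr_n\ge0$ be bounded in $L^\infty L^{5/3}$. Let $\vt_n>0$ be bounded in $L^\infty L^4\cap L^8L^8$, with $\vt_n\to\vt$ weakly in $L^2W^{1,2}$. Suppose that $\int_O(\vr s)(\vr_n,\vt_n)\varphi$ and $\int_Ob(\vr_n)\varphi$ are bounded in $BV(0,T)$ for all $\varphi\in C_c^\infty(O)$ and $b\in C^1_c[0,\infty)$. Then $\vt_n\to\vt$ in $L^4((0,T)\times O)$.
\end{Lemma}

\begin{proof}
Write $\Sigma=\vr s$. By \eqref{M5}, both $\Sigma(\vr_n,\vt_n)$ and $\Sigma(\vr_n,\vt)$ are bounded in $L^\infty L^{4/3}\cap L^{8/3}L^{8/3}$. By Lemma \ref{LG1}, the equi-integrable sequences $\Sigma(\vr_n,\vt_n)(\vt_n-\vt)$ and $b(\vr_n)(\vt_n-\vt)$ tend to zero weakly in $L^1$.

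By truncation and the Stone--Weierstrass theorem, $\Sigma(\vr_n,\vt)$ can be approximated in $L^2$, uniformly in $n$, by finite sums of products $b(\vr_n)\hat b(\vt)$ with $b,\hat b\in C^1_c[0,\infty)$. Hence $\iint\Sigma(\vr_n,\vt)(\vt_n-\vt)\to0$. Since $\Sigma-\frac{4a}3\vt^3$ is nondecreasing in $\vt$,
\[
\frac{4a}3\iint|\vt_n-\vt|^4\le\iint\big(\Sigma(\vr_n,\vt_n)-\Sigma(\vr_n,\vt)\big)(\vt_n-\vt)\to0 .\qedhere
\]
\end{proof}

By \eqref{U2}, \eqref{U6} and Proposition \ref{PU}, the Galerkin solutions satisfy these $BV$ bounds. For $O=\Omega$ the bounds are uniform in $N$ and $\ep$. For $O=\Td$ they are uniform in $N$ at fixed $\ep$.

\subsection{The limit $N\to\infty$}

\begin{Proposition}\label{PG}
Fix $\ep$. Along a subsequence, the Galerkin solutions $(\vr_N,\vt_N,\vu_N)$ and the gradients $\Grad\vu_N$ converge a.e. and in $L^1((0,T)\times\Td)$. The limit $(\vr,\vt,\vu)$ has bounded density and temperature, satisfies $|\Div\vu|\le1/\ep$, and solves \eqref{U2}. It obeys \eqref{U10} and \eqref{U11}, with $\xi|\vu|^2/\ep$ in place of $J$. For all $\bphi\in C_c^\infty([0,T)\times\Omega;R^3)$,
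\begin{equation}\label{G1}
\bigg|\int_0^T\!\!\int_\Omega\Big[\vr\vu\cdot D_{\vu}\bphi-\bF_\ep:\Grad\bphi+\vr\vc g\cdot\bphi\Big]+\int_\Omega\vr_{0,\ep}\vu_{0,\ep}\cdot\bphi(0)\bigg|\lesssim\ep\|\Div\bphi\|_{L^\infty}.
\end{equation}
\end{Proposition}

\begin{proof}
In this proof the constants $C$ may depend on $\ep$. Let $(\vr,\vt,\vu)$ be a weak limit. By \eqref{U15}, $|\Div\vu|\le1/\ep$, and $(\vr_N,\vt_N)$ ranges in a compact subset of $(0,\infty)^2$. The stress $\bF_N=\bF_\ep(\vr_N,\vt_N,\Grad\vu_N)$ converges weakly in $L^2$ to some $\overline\bF$.

\emph{Step 1: Temperature and velocity.} Lemma \ref{LG2} gives $\vt_N\to\vt$ a.e. Lemma \ref{LG1} gives $\vr_N\vu_N\to\vr\vu$ weakly, so \eqref{U2} holds in the limit. By \eqref{U4} and \eqref{U14}, $\int\vr_N\vu_N\cdot\bphi$ is bounded in $BV(0,T)$ for each trigonometric polynomial $\bphi$. Applying Lemma \ref{LG1} again, we get $\iint\vr_N|\vu_N-\vu|^2\to0$. Thus $\vu_N\to\vu$ in $L^2L^4$, and $\vu_N(t)\to\vu(t)$ in $L^2$ for a.e. $t$.

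\emph{Step 2: The density defect.} We have $\vr_N(t)\to\vr(t)$ weakly for every $t$. By \eqref{DL}, the identity $\frac{\rm d}{{\rm d}t}\int\vr^2=-\int\vr^2\Div\vu$ holds for the limit as well as for the approximations. We may assume that $\vr_N^2\Div\vu_N$ converges weakly in $L^2$. Then
\[
y(t)=\lim_N\|\vr_N(t)-\vr(t)\|^2_{L^2}
\]
exists for every $t$, is continuous, and satisfies
\[
y(\tau)=-\lim_N\int_0^\tau\!\!\int_{\Td}\Big[(\vr_N^2-\vr^2)\Div(\vu_N-\vu)+(\vr_N-\vr)^2\Div\vu\Big].
\]
Let $\ell$ be the weak limit in $L^2(0,T)$ of $\|\Grad(\vu_N-\vu)(t)\|_{L^2}$. It follows that
\begin{equation}\label{G2}
y(\tau)\le C\int_0^\tau\big(\ell\sqrt y+y\big).
\end{equation}

\emph{Step 3: The velocity defect.} Let $t_0$ be a time at which $\vu_N(t_0)\to\vu(t_0)$ in $L^2$ and $|\Div\vu(t_0)|\le1/\ep$. Suppose also that $t_0$ is a Lebesgue point of $\ell$ and of $\|\overline\bF\|_{L^2}^2$, and that
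\[
\int_I\|\vu-\vu(t_0)\|^2_{W^{1,2}}=o(\delta)\qquad\text{for } I=(t_0,t_0+\delta),\ \delta\to0 .
\]
Almost every $t_0$ has these properties.

Let $\vc z$ be a Fej\'er mean of $\vu(t_0)$. Then $|\Div\vc z|\le1/\ep$, and so $h_\ep(\Div\vu_N)\Div(\vu_N-\vc z)\ge0$. Taking $\bphi=\vu_N-\vc z$ in \eqref{U4} for large $N$, we obtain
\begin{multline*}
\int_I\!\int_{\Td}\bF_N:\Grad(\vu_N-\vc z)\le\frac12\int_{\Td}\vr_N|\vu_N-\vc z|^2(t_0)\\
+C\int_I\big(1+\|\vu_N\|_{L^4}\big)\big(1+\|\Grad\vc z\|_{L^2}\big)\|\vu_N-\vc z\|_{L^4}.
\end{multline*}
Let $N\to\infty$, and then let $\vc z\to\vu(t_0)$ in $W^{1,2}$. The right-hand side becomes $o(\delta)$. Also $\int_I\int\overline\bF:\Grad(\vu(t_0)-\vu)=o(\delta)$. Hence
\begin{equation}\label{G3}
\limsup_N\int_I\!\int_{\Td}\bF_N:\Grad(\vu_N-\vu)\le o(\delta).
\end{equation}

The map $z\mapsto[z]_\ep$ is monotone and bounded. Therefore
\begin{gather*}
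\big(\bF_N-\bF_\ep(\vr_N,\vt_N,\Grad\vu)\big):\Grad(\vu_N-\vu)\ge2\underline\mu\,|\Dz(\vu_N-\vu)|^2,\\
\big|\bF_\ep(\vr_N,\vt_N,\Grad\vu)-\bF_\ep(\vr,\vt_N,\Grad\vu)\big|\le C|\vr_N-\vr| .
\end{gather*}
In addition, $\bF_\ep(\vr,\vt_N,\Grad\vu)$ converges strongly in $L^2$. Combining these facts with \eqref{G3}, Korn's inequality and Young's inequality, we get
\[
\frac1\delta\Big(\int_I\ell\Big)^2\le\limsup_N\int_I\|\Grad(\vu_N-\vu)\|^2_{L^2}\le C\int_Iy+o(\delta).
\]
Thus $\ell^2\le Cy$ a.e. By \eqref{G2} and Gronwall's lemma, $y=0$, and then $\ell=0$. This proves the strong convergence of $\vr_N$ and $\Grad\vu_N$.

The uniform bounds pass to the limit by Fatou's lemma and weak lower semicontinuity. To get \eqref{G1}, test \eqref{U4} with the Fourier projections of $\bphi$, which converge in $C^1$. Then use \eqref{U14} and $\xi\bphi=0$.
\end{proof}

\section{Convergence of the penalized solutions}\label{C}

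Let $(\vr_n,\vt_n,\vu_n)$ be the limits given by Proposition \ref{PG} for a sequence $\ep_n\to0$. We write $D_n=D_{\vu_n}$, $\bF_n=\bF_{\ep_n}(\vr_n,\vt_n,\Grad\vu_n)$ and $\gamma=5/3$.

\subsection{Weak limits and boundary conditions}

Let $(\vr,\vt,\vu)$ be a weak limit in the spaces determined by \eqref{U10}. By \eqref{U11}, $\vu_n\to0$ and $\vt_n\to\vtB$ in measure outside $\Omega$. Since $\Omega$ is Lipschitz, the limit satisfies \eqref{i5}. Lemma \ref{LG2} applies with $O=\Omega$, so
\[
\vt_n\to\vt\quad\text{a.e. in }(0,T)\times\Td .
\]
The bound on $\log\vt_n$ shows that $\vt>0$ a.e.

The momenta $\vr_n\vu_n$ are bounded in $L^\infty L^{5/4}$, and $\vr_n\vu_n\otimes\vu_n$ is bounded in $L^2L^{30/29}$. By Lemma \ref{LG1}, $\vr_n\vu_n\to\vr\vu$ weakly. Thus $(\vr,\vu)$ solves \eqref{i1} on the torus, and consequently $\vr=0$ outside $\Omega$. By \eqref{G1}, the momenta satisfy the $BV$ hypothesis of Lemma \ref{LG1} in $\Omega$. Hence $\vr_n\vu_n\otimes\vu_n\to\vr\vu\otimes\vu$ weakly there.

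The viscous stresses are bounded in $L^{8/5}((0,T)\times\Td)$. The truncation in $\bS_{\ep_n}$ acts only on sets whose measure tends to zero. Therefore
\begin{equation}\label{C1}
(\bS_{\ep_n}-\bS)(\vr_n,\vt_n,\Grad\vu_n)\to0\quad\text{in }L^{3/2}((0,T)\times\Td).
\end{equation}

\subsection{Transported sequences and pressure estimates}

Let $\cQ=\Grad\Delta_x^{-1}\Div$ be the projection of periodic vector fields onto gradients. It is bounded on $L^r(\Td)$ for $1<r<\infty$. On matrix fields it acts row by row, with the convention $(\Grad\vc v)_{ij}=\partial_jv_i$.

\begin{Lemma}\label{LC1}
Let $2<r<\infty$ and $\frac1q=\frac12+\frac1r$. For a vector field $\vc f$, put $\phi=\Delta_x^{-1}\Div\vc f$. Then
\[
\|D_n\phi\|_{L^2W^{1,q}}+\|D_n\cQ\vc f\|_{L^2L^q}\le C(r)\big(\|D_n\vc f\|_{L^2L^q}+\|\vc f\|_{L^\infty L^r}\big).
\]
\end{Lemma}

\begin{proof}
Write $\vc w=\cQ\vc f=\Grad\phi$ and $\vc v=\vc f-\vc w$, so that $\Div\vc v=0$. In distributions,
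\begin{align*}
D_n\vc w+(\Grad\vu_n)^t\vc w&=\Grad D_n\phi,\\
D_n\vc v-(\vc v\cdot\Grad)\vu_n+\vc v\,\Div\vu_n&=\partial_t\vc v+\Div(\vc v\otimes\vu_n-\vu_n\otimes\vc v).
\end{align*}
These identities are elementary for smooth fields and extend by approximation. The first right-hand side is a gradient and the second is solenoidal. Adding them and applying $\cQ$ gives
\[
\Grad D_n\phi=\cQ\big[D_n\vc f+(\Grad\vu_n)^t\vc w-(\vc v\cdot\Grad)\vu_n+\vc v\,\Div\vu_n\big].
\]
Since $\int_{\Td}D_n\phi=-\int_{\Td}\phi\,\Div\vu_n$, the assertion follows from H\"older's inequality and \eqref{U10}.
\end{proof}

Let $\cT$ be the set of sequences $f=(f_n)$ of functions on $(0,T)\times\Td$ such that
\[
f_n\ \text{is bounded in }L^\infty L^r\ \text{for all }r<\infty,\qquad D_nf_n\ \text{is bounded in }L^2L^q\ \text{for all }q<2 .
\]
By \eqref{DL}, $\cT$ is an algebra. It contains $(\vr_n/(1+\vr_n))$ and is closed under $f\mapsto\arctan f$. By Lemma \ref{LC1}, $\cQ$ maps $\cT^3$ into itself. Every element of $\cT$ satisfies the $BV$ hypothesis of Lemma \ref{LG1}.

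Let $\chi\in C_c^\infty((0,T)\times\Omega)$. Suppose that $\bphi\in L^\infty W^{1,30}$, $D_n\bphi\in L^2W^{1,15/8}$, and $\Div\bphi$ is bounded. Then $\bphi$ is bounded, and $D_n\bphi$, $\partial_t\bphi\in L^2L^5$. Mollification does not increase $\|\Div(\chi\bphi)\|_{L^\infty}$, so \eqref{G1} extends to $\chi\bphi$:
\begin{equation}\label{C2}
\iint\bF_n:\Grad(\chi\bphi)=\iint\Big[\vr_n\vu_n\cdot\big(\chi D_n\bphi+\bphi D_n\chi\big)+\chi\vr_n\vc g\cdot\bphi\Big]+O\big(\ep_n\|\Div(\chi\bphi)\|_{L^\infty}\big).
\end{equation}

Fix a smooth concave function $T_1$ with $T_1(z)=z$ for $z\le1$ and $T_1(z)=2$ for $z\ge3$. Set $T_k(z)=kT_1(z/k)$.

\begin{Lemma}\label{LC2}
The sequence $p(\vr_n,\vt_n)$ is equi-integrable on $(0,T)\times K$ for every compact $K\subset\Omega$.
\end{Lemma}

\begin{proof}
Let $b_k(\vr)=T_k((1+\vr)^{1/18})$. Then $b_k(\vr_n)$ is bounded in $L^\infty L^{30}$ uniformly in $k,n$, and $|D_nb_k(\vr_n)|\le b_k(\vr_n)|\Div\vu_n|$. Take $\bphi=\Delta_x^{-1}\Div(b_k(\vr_n)\bI)$ and $\chi\ge0$ in \eqref{C2}. By Lemma \ref{LC1} with $r=30$, the field $\bphi$ is bounded in $L^\infty W^{1,30}$ and $D_n\bphi$ is bounded in $L^2L^5$, uniformly in $k,n$. The divergence of $\bphi$ is $b_k(\vr_n)$ minus its spatial mean. Hence
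\[
\iint\chi\,p(\vr_n,\vt_n)\,b_k(\vr_n)\le C(\chi)(1+k\ep_n).
\]
It follows that $\limsup_n\iint_{\{\vr_n\ge k^{18}\}}\chi\vr_n^\gamma\le C(\chi)/k$. The remaining part of the pressure is bounded in $L^2$ by \eqref{U13}. Neighbourhoods of $t=0$ and $t=T$ are controlled by the $L^\infty L^1$ bound.
\end{proof}

In particular, $\bF_n\to\overline\bF$ weakly in $L^1((0,T)\times K)$. The momentum equation in Definition \ref{MD} holds with $\overline\bF$ in place of $\bS-p\bI$.

\subsection{The local problem}

Let $\cA\subset\cT$ be the smallest set containing $1$ and $(\vr_n/(1+\vr_n))$ that is closed under rational linear combinations, products, $\arctan$, and taking components of $\cQ\vc f$ for $\vc f\in\cA^3$. This set is countable. Let $\cA_b$ consist of its uniformly bounded sequences.

We apply the fundamental theorem on Young measures \cite{Va}. A subsequence of $(\vr_n,\Grad\vu_n,(f_n)_{f\in\cA})$ generates probability measures $\nu_{t,x}$ on the Polish space $[0,\infty)\times R^{3\times3}\times R^{\cA}$. We denote the coordinates by $R$, $G$ and $f$, and regard them as random variables. The symbols $\av{\cdot}$ and $\|\cdot\|$ stand for the expectation and the $L^2$ norm with respect to $\nu_{t,x}$. We write $\widetilde X=X-\av X$.

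Let $F$ be a continuous function of the temperature and of finitely many coordinates. Since $\vt_n\to\vt$ a.e., the temperature enters $\av F$ only as the parameter $\vt(t,x)$. We use the following standard properties.
\begin{itemize}
\item If the sequence corresponding to $F$ is equi-integrable, its weak limit is $\av F$.
\item If $F\ge0$ and the sequence is bounded in $L^1$, then $\av F\in L^1$.
\item The sequence converges in measure if and only if $F$ is almost surely constant at a.e. $(t,x)$. In particular, the algebraic relations between elements of $\cA$ hold almost surely.
\end{itemize}
Thus $\av R=\vr$ and $\av G=\Grad\vu$. By \eqref{C1} and Lemma \ref{LC2}, $\overline\bF=\av\bF$ in $(0,T)\times\Omega$, where
\[
\bF=2\mu(R,\vt)G^0+\big(\eta(R,\vt)\tr G-p(R,\vt)\big)\bI .
\]
The superscript $0$ denotes the traceless symmetric part. By \eqref{U1} and the bound on the full dissipation $\sigma$ in \eqref{U11},
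\begin{equation}\label{C3}
\cD:=1+\vt^8+\av{R^\gamma+|G|^2+\mu_0(\vt)|G^0|^2+\eta_0(\vt)(\tr G)^2}\in L^1((0,T)\times\Td).
\end{equation}

\begin{Lemma}\label{LC3}
For a.e. $(t,x)\in(0,T)\times\Omega$, the following holds for all $A,B\in\cA^{3\times3}$, with $\Phi=\cQ A$.
\begin{itemize}
\item[\rm(a)] If $\cQ B=0$, then $\langle\widetilde G:\widetilde B\rangle=\langle\widetilde\Phi:\widetilde B\rangle=0$.
\item[\rm(b)] If $\tr\Phi\in\cA_b$, then $\langle\bF:\widetilde\Phi\rangle=0$.
\end{itemize}
\end{Lemma}

\begin{proof}
By countability, we may fix $A$ and $B$. Let $\bphi_n=\Delta_x^{-1}\Div A_n$. This sequence is bounded in $L^\infty W^{1,r}$ for all $r<\infty$. By Lemma \ref{LC1}, $D_n\bphi_n$ is bounded in $L^2W^{1,q}$ for all $q<2$. Hence $\partial_t\bphi_n$ is bounded in $L^2L^5$, and $\bphi_n\to\bphi$ uniformly, with $\Grad\bphi=\av\Phi$. It follows that $D_n\bphi_n\to D_{\vu}\bphi$ weakly in $L^2W^{1,q}$.

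(a) The rows of $B_n$ are solenoidal. For $\vc v_n=\vu_n$ or $\vc v_n=\bphi_n$, we therefore have
\[
\iint\chi\Grad\vc v_n:B_n=-\iint(\vc v_n\otimes\Grad\chi):B_n .
\]
By Lemma \ref{LG1}, the right-hand side converges to the same expression formed with the weak limits. So the weak limit of $\Grad\vc v_n:B_n$ is the product of the weak limits.

(b) Take $\bphi_n$ in \eqref{C2}. Its divergence is uniformly bounded, so the error term tends to zero. Apply Lemma \ref{LG1} to $\vr_n\vu_n$ and $D_n\bphi_n$, with $r=5/4$ and $15/8<q<2$. The right-hand side of \eqref{C2} converges to
\[
\iint\Big[\vr\vu\cdot D_{\vu}(\chi\bphi)+\chi\vr\vc g\cdot\bphi\Big]=\iint\overline\bF:\Grad(\chi\bphi).
\]
The equality is the limit momentum equation tested with $\chi\bphi$. This test is justified by mollification. Indeed, the limit pressure is integrable and $\Div(\chi\bphi)$ is bounded, the other fluxes are integrable with an exponent above one, and $\partial_t\bphi\in L^2L^5$.

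Cancelling the terms containing $\bphi\otimes\Grad\chi$, we find
\[
\iint\chi\,\bF_n:\Grad\bphi_n\to\iint\chi\av\bF:\av\Phi .
\]
The integrands on the left are equi-integrable, because the pressure is multiplied only by the bounded function $\Div\bphi_n$. By \eqref{C1}, their weak limit is $\chi\av{\bF:\Phi}$.
\end{proof}

Let $\mathcal F$ be the completed $\sigma$-field generated by the coordinates $f\in\cA$. The variable $R$ is $\mathcal F$-measurable. Define
\[
\hat G=\av{G\,|\,\mathcal F},\qquad W=\hat G-\Grad\vu,\qquad \omega=\tr W .
\]
The conditional expectation removes the oscillations of $\Grad\vu_n$ that are uncorrelated with the elements of $\cA$. Such oscillations have no effect on the density.

\begin{Proposition}\label{PC}
For a.e. $(t,x)\in(0,T)\times\Omega$,
\begin{equation}\label{C4}
\|\widetilde{R^\gamma}\|^2\lesssim\mu_0\cD,\qquad \|\omega\|^2\lesssim\cD/\mu_0 .
\end{equation}
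If, in addition, $\vr(t,x)>0$, then
\begin{equation}\label{C5}
\Gamma:=\av{R^\gamma\omega}\ge-C\,\cD\Big(\frac{\av{R^\gamma}}{\vr^\gamma}-1\Big).
\end{equation}
\end{Proposition}

\begin{proof}
Fix $(t,x)$ and omit the parameter $\vt$. The algebra $\cA_b$ generates $\mathcal F$, because it contains $\arctan f$ for all $f\in\cA$. By the monotone class theorem, it is dense in $L^2(\mathcal F)$, and an element of $L^1(\mathcal F)$ is determined by its integrals against $\cA_b$. Let $V$ be the closure in $L^2(\mathcal F)^{3\times3}$ of
\[
\{\widetilde{\cQ A}:\ A\in\cA^{3\times3}\}.
\]
It is a linear subspace.

\emph{Step 1: $W\in V$, and Korn's inequality.} Let $A\in\cA^{3\times3}$ and $B=A-\cQ A$. By Lemma \ref{LC3}(a), $\widetilde B$ is orthogonal to both $W$ and $\widetilde{\cQ A}$. Hence
\[
\|W-\widetilde{\cQ A}\|\le\|W-\widetilde A\|\le\|W-A\| .
\]
By density, $W\in V$.

For $\Phi=\cQ A$, the matrix $\Phi^t-(\tr\Phi)\bI$ has solenoidal rows. Lemma \ref{LC3}(a) and passage to the closure give
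\begin{equation}\label{C6}
\av{\Psi:\Psi^t}=\|\tr\Psi\|^2,\qquad\text{hence}\qquad \|\Psi^0\|^2=\tfrac12\|\Psi\|^2+\tfrac16\|\tr\Psi\|^2\qquad\text{for }\Psi\in V .
\end{equation}
Since $\|W^0\|\le\|G^0\|$, this proves the second bound in \eqref{C4}.

\emph{Step 2: The pressure is square integrable.} The stress $\bF$ is affine in $G$, with $\mathcal F$-measurable coefficients. In Lemma \ref{LC3}(b) we may therefore replace it by
\[
\hat\bF=2\mu(R)\hat G^0-\pi\bI,\qquad \pi=p(R)-\eta(R)\tr\hat G\in L^1(\mathcal F).
\]
For $f\in\cA$, let $\Phi_f=\cQ(f\bI)$. This matrix is symmetric. Its trace is $f$ minus the spatial mean of $f$. The spatial means converge strongly, being bounded in $W^{1,2}(0,T)$. Thus $\tr\widetilde{\Phi_f}=\widetilde f$, and $\|\widetilde{\Phi_f}\|=\|\widetilde f\|$ by \eqref{C6}. For $f\in\cA_b$, Lemma \ref{LC3}(b) gives
\[
|\av{\widetilde\pi f}|=\big|\langle2\mu(R)\hat G^0:\widetilde{\Phi_f}\rangle\big|\lesssim\mu_0\|G^0\|\,\|f\| .
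\]
Hence $\pi\in L^2(\mathcal F)$ and $\|\widetilde\pi\|^2\lesssim\mu_0\cD$. Also, by \eqref{M4}, \eqref{M7} and \eqref{M8},
\[
\|\eta(R)\tr\hat G\|^2\lesssim\mu_0\cD,\qquad \|p_1(R)\|^2\lesssim\vt^4\vr^{2/3}\lesssim\cD .
\]
The first bound in \eqref{C4} follows.

\emph{Step 3: The elliptic problem.} We claim that
\begin{equation}\label{C7}
\langle\hat\bF:\Psi\rangle=0\qquad\text{for all }\Psi\in V .
\end{equation}
Let $\Phi=\cQ A$ and $f=\tr\Phi$. The field $\Phi-\Phi_f=\cQ(A-f\bI)$ has zero trace, so Lemma \ref{LC3}(b) applies to it. Choose $f^j\in\cA_b$ with $f^j\to f$ in $L^2(\mathcal F)$. Then $\widetilde{\Phi_{f^j}}\to\widetilde{\Phi_f}$ in $L^2$, and Lemma \ref{LC3}(b) applies to each $\Phi_{f^j}$. Since $\hat\bF\in L^2$ by Step 2, we obtain \eqref{C7}.

\emph{Step 4: The energy estimate.} Let $\vr>0$ and take $\Psi=W$ in \eqref{C7}. As $\av W=0$,
\begin{align*}
p_\infty\Gamma={}&\av{2\mu(R)|W^0|^2+\eta(R)\omega^2}+2\av{(\mu(R)-\mu(\vr))W^0}:\Dz\vu\\
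&+\av{(\eta(R)-\eta(\vr))\omega}\Div\vu-\av{(p_1(R)-p_1(\vr))\omega}.
\end{align*}
Put $H(z)=z^\gamma-1-\gamma(z-1)$. Examining $z\to0$, $z\to1$ and $z\to\infty$, we see that
\[
\min\{1,|\log z|^2\}+(z^{1/3}-1)^2\lesssim H(z).
\]
Let $m^2=\av{H(R/\vr)}=\av{R^\gamma}/\vr^\gamma-1$. By \eqref{M8} and \eqref{M4},
\[
\|\mu(R)-\mu(\vr)\|\lesssim\mu_0m,\quad \|\eta(R)-\eta(\vr)\|\lesssim(1+\eta_0)m,\quad \|p_1(R)-p_1(\vr)\|\lesssim\vt^2\vr^{1/3}m .
\]
Together with \eqref{C6}, this yields
\[
p_\infty\Gamma\ge\mu_0\|W\|^2-C\Big(\mu_0|\Dz\vu|+(1+\eta_0)|\Div\vu|+\vt^2\vr^{1/3}\Big)m\|W\| .
\]
By Jensen's inequality and \eqref{M7}, the square of the bracket is at most $C\mu_0\cD$. Young's inequality gives \eqref{C5}.
\end{proof}

\subsection{Strong convergence of the density}

Put $M=\av{R^\gamma}$ and $Y=M^{1/\gamma}\ge\vr$. We show that $Y=\vr$. Outside $\Omega$ we have $R=0$ almost surely, so $Y=\Gamma=0$ there. Note that
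\[
Y-\vr\le\av{|Y-R|}\le\av{|M-R^\gamma|^{1/\gamma}}\le\|\widetilde{R^\gamma}\|^{3/5} .
\]
Hence \eqref{C4} implies
\begin{equation}\label{C8}
|\Gamma|\le\|\widetilde{R^\gamma}\|\,\|\omega\|\lesssim\cD\in L^1,\qquad (Y-\vr)^2\lesssim\cD+\mu_0^{3/2}\in L^1 .
\end{equation}

\emph{Step 1: Renormalization.} Let $b\in C^1[0,\infty)$ with $b'\in C_c[0,\infty)$. Pass to the limit in the renormalized equation for $\vr_n$, using Lemma \ref{LG1}. We get
\begin{equation}\label{C9}
D_{\vu}\av{b(R)}=-\av{Rb'(R)}\Div\vu+\av{(b(R)-Rb'(R))\,\omega},\qquad \av{b(R)}\big|_{t=0}=b(\vr_0).
\end{equation}
For $\vr^{(k)}=\av{T_k(R)}$ and $M^{(k)}=\av{T_k(R^\gamma)}$ this reads
\begin{align*}
D_{\vu}\vr^{(k)}&=-\av{RT_k'(R)}\Div\vu+\av{\big(T_k(R)-RT_k'(R)\big)\omega},\\
D_{\vu}M^{(k)}&=-\gamma\av{R^\gamma T_k'(R^\gamma)}\Div\vu+\av{\big(T_k(R^\gamma)-\gamma R^\gamma T_k'(R^\gamma)\big)\omega}.
\end{align*}
Apply \eqref{DL} to $F(\vr^{(k)},M^{(k)})$ with $F\in C^1_c(R^2)$, and let $k\to\infty$.

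By concavity of $T_k$, the coefficients of $\Div\vu$ are bounded by $\vr^{(k)}$ and $\gamma M^{(k)}$. They are therefore bounded wherever $\nabla F\ne0$. The factors multiplying $\omega$ are Lipschitz functions of $R^\gamma$, uniformly in $k\ge1$. Since $\av\omega=0$, the corresponding terms are dominated by $C\|\widetilde{R^\gamma}\|\|\omega\|\lesssim\cD$. They converge pointwise to $0$ and to $-(\gamma-1)\Gamma$, respectively. By dominated convergence, for a.e. $\tau$,
\begin{multline}\label{C10}
\int_{\Td}F(\vr,M)(\tau)-\int_{\Td}F(\vr_0,\vr_0^\gamma)\\
=\int_0^\tau\!\!\int_{\Td}\Big[\big(F-\vr\,\partial_\vr F-\gamma M\partial_MF\big)\Div\vu-(\gamma-1)\partial_MF\,\Gamma\Big].
\end{multline}

\emph{Step 2: A logarithmic functional.} Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. For $0<\delta,\lambda<1$ and $K\ge1$, set
\[
F=\zeta\Big(\frac\vr\delta\Big)\Big(1-\zeta\Big(\frac YK\Big)\Big)\vr\,L(z),\qquad z=\frac Y\vr-1,\qquad L(z)=\log\Big(1+\frac z\lambda\Big).
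\]
On the set $\{0\le\vr\le M^{1/\gamma}\}$, this is the restriction of a function in $C^1_c(R^2)$. It vanishes at $(\vr_0,\vr_0^\gamma)$. We have $\gamma M\partial_M=Y\partial_Y$, and $\vr L(z)$ is homogeneous of degree one in $(\vr,Y)$. Therefore only derivatives of the two cut-offs contribute to the coefficient of $\Div\vu$ in \eqref{C10}.

Since $\vr L(z)\le(Y-\vr)/\lambda$, the terms containing $\zeta'(Y/K)$ are bounded by
\[
\frac C\lambda\,1_{\{Y\ge K\}}\big((Y-\vr)|\Div\vu|+|\Gamma|\big).
\]
By \eqref{C8}, their integral tends to zero as $K\to\infty$. For the remaining term with $\Gamma$, use \eqref{C5} and $Y^{1-\gamma}(Y^\gamma-\vr^\gamma)\le\gamma\vr z$. On $\{\vr\ge\delta\}$ we find
\[
-L'(z)\,Y^{1-\gamma}\,\Gamma\lesssim\cD\,\vr^{1-\gamma}zL'(z)\le\delta^{1-\gamma}\cD .
\]
Letting $K\to\infty$, we arrive at
\begin{equation}\label{C11}
\int_{\Td}\zeta\Big(\frac\vr\delta\Big)\vr L(z)(\tau)\lesssim\iint_{\{\delta\le\vr\le2\delta\}}\vr L(z)|\Div\vu|+\delta^{1-\gamma}\iint\cD .
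\end{equation}

Now $\vr L(z)\le\vr\log(1/\lambda)+(Y-\vr)$, and $L(z)/\log(1/\lambda)\to1$ as $\lambda\to0$ whenever $z>0$. Divide \eqref{C11} by $\log(1/\lambda)$ and let $\lambda\to0$. By Fatou's lemma and \eqref{C8},
\[
\int_{\Td}\zeta\Big(\frac\vr\delta\Big)\vr\,1_{\{Y>\vr\}}(\tau)\lesssim\delta\iint|\Div\vu| .
\]
Finally let $\delta\to0$. We conclude that $Y=\vr$ a.e. on $\{\vr>0\}$. By strict convexity, $R=\vr$ almost surely there. The same is true on $\{\vr=0\}$, because $R\ge0$. Thus, for a subsequence,
\begin{equation}\label{C12}
\vr_n\to\vr\quad\text{a.e. and in }L^1((0,T)\times\Td).
\end{equation}

It follows that $\overline\bF=\bS(\vr,\vt,\Grad\vu)-p(\vr,\vt)\bI$, which is part (ii) of Definition \ref{MD}. Part (i) follows from \eqref{i1} and \eqref{C9}, since $\vr$, $\vr_0$ and $\vu$ vanish outside $\Omega$.

\subsection{Entropy and ballistic energy}

By Proposition \ref{PG}, for each $n$ there is a Galerkin solution with parameter $\ep_n$ whose $L^1$ distance from $(\vr_n,\vt_n,\vu_n)$ is at most $1/n$. In this subsection, the index $n$ refers to these solutions. They satisfy \eqref{U6}, \eqref{U8}, \eqref{U10} and \eqref{U11}. Moreover, $(\vr_n,\vt_n)\to(\vr,\vt)$ a.e., while $\vu_n\to\vu$ and $\log\vt_n\to\log\vt$ weakly in $L^2W^{1,2}$.

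By \eqref{M5}, \eqref{M9} and the bound on $\vt_n^{\beta+8/3}$, the sequences $\vr_ns_n$, $\sqrt{\kappa_n}$ and $\sqrt{\vr_n}$ converge strongly in $L^2$. Consequently,
\begin{gather*}
\sqrt{\kappa_n}\,\Grad\log\vt_n\to\sqrt\kappa\,\Grad\log\vt,\qquad \sqrt{\vr_n}\,\vu_n\to\sqrt\vr\,\vu\qquad\text{weakly in }L^2,\\
\kappa_n\Grad\log\vt_n\to\kappa\Grad\log\vt,\qquad \vr_ns_n\vu_n\to\vr s\vu\qquad\text{weakly in }L^1 .
\end{gather*}

By Egorov's theorem, there are sets $E$ with complement of arbitrarily small measure on which $\vr_n$, $\vt_n$ and $1/\vt_n$ converge uniformly to bounded functions. Let $E_n=E\cap\{|\Grad\vu_n|\le\ep_n^{-1/3}\}$. For large $n$, no truncation is active on $E_n$, so
\[
\sigma_n^\flat=\bS(\vr_n,\vt_n,\Grad\vu_n):\Ds\vu_n\qquad\text{on }E_n .
\]
Also $1_{E_n}\Grad\vu_n\to1_E\Grad\vu$ weakly in $L^2$. Use weak lower semicontinuity of nonnegative quadratic forms, and then exhaust the cylinder by the sets $E$. This gives
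\begin{equation}\label{C13}
\iint\varphi\,\varsigma\le\liminf_n\iint\varphi\,\varsigma_n^\flat\qquad\text{for all bounded }\varphi\ge0 .
\end{equation}
The same argument and \eqref{U11} show that $\bS:\Ds\vu\in L^1$. As $\xi=0$ in $\Omega$, passing to the limit in \eqref{U6} proves part (iii) of Definition \ref{MD}.

Let $\tvt$ be as in part (iv), extended by $\vtB$ outside $\Omega$. In \eqref{U8}, discard the nonnegative terms $\sigma-\sigma^\flat$, $J$ and $\xi\Pi/\ep$. Integrate over $(0,\tau)$, and then against an arbitrary nonnegative test function of $\tau$. The kinetic energy is weakly lower semicontinuous, Fatou's lemma applies to $\vr_ne_n$, and \eqref{C13} applies to the entropy production. All other terms converge. We obtain the inequality in (iv) with $\Td$ in place of $\Omega$.

Outside $\Omega$ we have $\vr=0$, $\vu=0$ and $\vt=\tvt=\vtB$. There,
\[
\vr e-\tvt\vr s=-\frac a3\vtB^4,\qquad \vr s\,\partial_t\tvt=\partial_t\Big(\frac a3\vtB^4\Big),\qquad \tvt\varsigma=\kappa\Grad\log\vt\cdot\Grad\tvt .
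\]
As in \cite{BFLMY}, the exterior contributions to the two sides cancel. This proves (iv) and completes the proof of Theorem \ref{MT}. \qed

\section{Conclusion}

The weak solution theory for the Dirichlet problem \eqref{i1}--\eqref{i5} extends to transport coefficients that depend on the full thermodynamic state. The effective viscous flux identity is replaced by the local problem \eqref{C7}. Its consequence \eqref{C5} does not say that density oscillations decay. It bounds their growth rate by an integrable function, which is enough to prevent their creation from strongly convergent data.

The argument uses that the viscosities are bounded in the density at each fixed temperature, and that the shear viscosity is bounded from below. The radiation terms are used for the compactness of the temperature. Viscosities that degenerate at vacuum or grow without bound with the density, and the case $a=0$, are not covered by Theorem \ref{MT}.

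\end{document}
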